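\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}
\newtheorem{Def}{Definition}
\newtheorem{Prop}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Cor}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\te}{\theta}
\newcommand{\om}{\omega}
\numberwithin{equation}{section}

\title{Minimax rates over convex models for arbitrary norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the minimax risk over a convex model when the loss is unrelated to the natural distance of the experiment. For independent observations and for Gaussian white noise, we show that a local packing modulus determines this risk up to logarithmic factors, for every norm. Fano's method therefore always finds the right polynomial rate, under mild conditions on the size of the model. For symmetric sets in the Gaussian model, the worst ratio between the risk and the modulus in dimension $d$ is exactly of order $\log d$, and a polyhedral estimator is minimax within this factor. The proofs adapt a halving recursion from the maxiset theory of model selection.
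\end{abstract}
\maketitle

\textbf{Keywords:} convex models, Fano's lemma, metric entropy, minimax risk, modulus of continuity, polyhedral estimators.

\textbf{AMS MOS:} 62C20, 62G05, 62G07, 41A46.

\section{Introduction}
A basic aim of minimax theory is to read the best possible accuracy from the geometry of the model. This has been achieved when the loss is the distance which governs testing, and when the target is a single linear functional. Most losses of interest fall in neither case: $\mathbb{L}_p$ and Sobolev norms, operator norms, Wasserstein distances, or the error on the signal in an inverse problem. Their rates are usually found one model at a time. Our goal is to give one formula for all of them when the model is convex.

\noindent Let $\Theta$ be a convex subset of a real vector space. We consider two observation schemes, each with its own distance $h$.
\begin{itemize}
\item[(S)] \emph{Sampling.} We observe $X_1,\dots,X_n$, independent with density $p_\te$ with respect to a $\sigma$-finite measure $\mu$. The map $\te\mapsto p_\te$ is affine, and
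\[h^2(\te,\te')=\int(\sqrt{p_\te}-\sqrt{p_{\te'}})^2\,d\mu.\]
\item[(G)] \emph{White noise.} We observe $Y=A\te+n^{-1/2}\xi$, where $A$ is a linear map into a separable Hilbert space with norm $|\cdot|$ and $\xi$ is a standard Gaussian white noise. Here $h(\te,\te')=|A\te-A\te'|$.
\end{itemize}
The loss is a pseudo-distance $\ell$ on $\Theta$ such that
\begin{equation}\label{conv}
\ell^2\ \text{is convex on}\ \Theta\times\Theta.
\end{equation}
Every seminorm satisfies (\ref{conv}), as do the Hellinger distance and the Wasserstein distances $W_p$, $1\le p\le2$. We assume throughout that, for each $\delta>0$, the smallest number $N(\delta)$ of closed $\ell$-balls of radius $\delta$ which cover $\Theta$ is finite. The minimax risk is
\[
R_n=\inf_{\hat\te}\sup_{\te\in\Theta}\big(\E_\te\,\ell^2(\hat\te,\te)\big)^{1/2},
\]
the infimum being over estimators with values in $\Theta$.

\subsection{Entropy and moduli of continuity}\label{s:earlier}
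The following quantity contains the two classical ways of measuring the difficulty of a model.
\begin{Def}
For $t>0$ and an integer $k\ge1$, let
\[
\om_k(t)=\sup\Big\{\min_{1\le i<j\le 2^k}\ell(\te_i,\te_j):\ \te_0,\te_1,\dots,\te_{2^k}\in\Theta,\ \max_i h^2(\te_0,\te_i)\le \frac kt\Big\}.
\]
The packing modulus is the non-increasing function $\om(t)=\sup_{k\ge1}\om_k(t)$.
\end{Def}
\noindent The packing modulus is what Fano's method, in the form of Ibragimov and Has'minskii \cite{IK}, gives for the best choice of hypotheses. We recall this standard bound; the constants are checked in Section~\ref{s:fano}.
\begin{Prop}\label{fano}
In model {\rm (G)}, $R_n\ge\om(2n)/7$. In model {\rm (S)}, assume that there is a function $f$ such that
\begin{equation}\label{env}
p_\te\le f\ \text{ for all }\te\in\Theta,\qquad S=\int f\,d\mu<\infty.
\end{equation}
Then $R_n\ge\om\big(100\,n\log(enS)\big)/7$.
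\end{Prop}
\noindent The question is whether this bound can be reversed. The answer is known to be positive in two situations.

\noindent The first is $\ell\asymp h$. This is the theory of Le Cam \cite{LC}, Birg\'e \cite{Bi} and Yang and Barron \cite{YB}. It was completed, up to constants, by Neykov \cite{Ne} for convex sets in the Gaussian model and by Shrotriya and Neykov \cite{SN} for convex classes of bounded densities. Recent algorithmic work such as \cite{Ne2} also concerns the Euclidean loss.

\noindent The second is $\ell(\te,\te')=|L(\te-\te')|$ for a linear form $L$. The two-point modulus $\om_1$ then gives the risk. We refer to Donoho and Liu \cite{DL}, Donoho \cite{Do}, Juditsky and Nemirovski \cite{JN09} and Polyanskiy and Wu \cite{PW}.

\noindent For other losses, Juditsky and Nemirovski \cite{JN18,JN20} prove that linear and polyhedral estimators are minimax up to logarithms under structural assumptions. These essentially ask that $\Theta$ and the dual ball of the loss be described by quadratic matrix constraints, or that the problem be diagonal. For a general convex model, tests between the balls of a covering give an error of order
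\begin{equation}\label{old}
\delta+\om_1\big(n/\log N(\delta)\big).
\end{equation}
The factor $\log N(\delta)$ is typically the dimension, or a power of $n$. A gap of the same kind separates the upper and lower bounds obtained from the decision-estimation coefficient \cite{FKQR}. For convex models, Chen et al.\ \cite{CF} reduce it to a polynomial gap in the sample size. To our knowledge, no characterization up to logarithms was available for general convex models and general norms.

\subsection{The maxiset point of view}
Our approach comes from the work of Autin, Le Pennec, Loubes and Rivoirard \cite{ALLR}. They reverse the oracle inequality of model selection: if a penalized estimator converges at a given rate, then so does the deterministic trade-off between bias and complexity. They do not compare the two quantities in one step. They use a dyadic recursion, in which the complexity is multiplied by a factor smaller than one and the error made at each step is charged to the risk.

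\noindent We use this scheme to reverse Proposition~\ref{fano}. The complexity is now the entropy of a finite description of the estimation error. Each step halves this entropy and costs a multiple of $\om$, which the risk dominates. In \cite{ALLR} the costs form a geometric series. Here they may all have the same size, which explains our logarithmic factors.

\noindent Several other ingredients are borrowed. Summing information along the sample is the device of \cite{YB}; see also \cite{El,RV}. The control of a conditional mean by mutual information appears in \cite{RV,RZ} and is combined with chaining in \cite{AAV}. Iterated coverings with a Euclidean ball on one side are familiar from the duality of entropy numbers \cite{TJ,AMS}.

\subsection{Overview of the paper}
Our main result, Theorem~\ref{main}, bounds $R_n$ by a multiple of
\[
\delta+J\,\om\big(n/(300J)\big),\qquad J\approx\log\log N(\delta).
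\]
Compared with (\ref{old}), the two-point modulus is replaced by the packing modulus, which is still a lower bound, and the entropy is replaced by its logarithm. Theorem~\ref{finite} is a version for norms in finite dimension. Theorem~\ref{poly} gives the optimal logarithmic factor and an explicit form of estimator for symmetric sets in model (G).

\noindent These results are stated in Section~\ref{s:main}. Section~\ref{s:ill} shows that a logarithmic factor is unavoidable, discusses the assumptions and compares the two observation schemes. The main proofs are collected in Section~\ref{s:proofs}.

\section{Main results}\label{s:main}
The letter $C$ denotes a numerical constant, and $\log$ is the natural logarithm.

\subsection{The case of general losses}
The upper bound requires no assumption beyond those of the introduction. In particular, it does not use (\ref{env}).
\begin{Th}\label{main}
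Let $\delta>0$ and let $J\ge1$ be an integer such that $\log N(\delta)\le2^J$. In both models {\rm (S)} and {\rm (G)}, for every $n\geq 1$,
\[
R_n\le4\delta+11\,J\,\om\Big(\frac{n}{300J}\Big).
\]
\end{Th}
\noindent For the usual nonparametric classes, $\log N(\delta)$ is at most a power of $1/\delta$. We may then take $\delta=n^{-\alpha}$ and $J$ of order $\log n$. Together with Proposition~\ref{fano} and the monotonicity of $\om$, this identifies the convex models on which a given rate can be achieved.
\begin{Cor}\label{cor}
Assume that $\log N(\delta)=O(\delta^{-b})$ as $\delta\to0$, for some $b>0$. In model {\rm (S)}, assume also (\ref{env}). For every $\alpha>0$, the following properties are equivalent:
\begin{itemize}
\item[(i)] $R_n=O\big(n^{-\alpha}(\log n)^{c}\big)$ for some $c\ge0$;
\item[(ii)] $\om(n)=O\big(n^{-\alpha}(\log n)^{c}\big)$ for some $c\ge0$.
\end{itemize}
\end{Cor}
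\noindent The corollary applies to convex classes of densities, to linear inverse problems with a convex constraint, and to mixture models, in which $\te$ is the mixing measure. No relation between $\ell$ and $h$ is needed.

\subsection{The case of norms}
Suppose now that $\ell(\te,\te')=\|\te-\te'\|$ for a seminorm of finite rank $d\ge1$, the rank being the codimension of the kernel. Let $\lambda\ge1$. Contracting a configuration towards $\te_0$ by the factor $\lambda$ divides $\ell$ by $\lambda$. It divides $h^2(\te_0,\cdot)$ by $\lambda^2$ in model (G), and by at least $\lambda$ in model (S), since $h^2$ is convex. Hence
\begin{equation}\label{scale}
\om(t)\le\sqrt\lambda\,\om(\lambda t)\ \text{ in (G)},\qquad \om(t)\le\lambda\,\om(\lambda t)\ \text{ in (S)}.
\end{equation}
The covering numbers can be removed from the statement.
\begin{Th}\label{finite}
With $J=\lceil\log_2(3d)\rceil$, we have $R_n\le22\,J\,\om\big(n/(300J)\big)$ in both models. Consequently, in model {\rm (G)},
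\[
\frac{\om(n)}{10}\le R_n\le C\log^{3/2}(2d)\,\om(n),
\]
and in model {\rm (S)}, under (\ref{env}),
\[
\frac{\om(n)}{700\log(enS)}\le R_n\le C\log^2(2d)\,\om(n).
\]
\end{Th}
\noindent The estimators behind Theorems~\ref{main} and~\ref{finite} come from a minimax theorem. For symmetric sets in model (G), we can describe an estimator and improve the bound. Let $\Theta=-\Theta$ be a compact convex subset of a Euclidean space, and let $A$ map this space into another Euclidean space. Denote the dual ball of the loss by
\[
T=\{u:\ \langle u,x\rangle\le\|x\|\ \text{for all }x\}.
\]
The maximal bias of $\langle v,Y\rangle$ as an estimator of $\langle u,\te\rangle$ is
\[
b(u,v)=\max_{\te\in\Theta}\{\langle u,\te\rangle-\langle v,A\te\rangle\}.
\]
With a finite non-empty set $m$ of vectors $v$, we associate the polyhedral estimator of \cite{JN20},
\[
\hat\te_m\in\arg\min_{\te\in\Theta}\ \max_{v\in m}|\langle v,Y-A\te\rangle|,
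\]
and the deterministic quantities
\[
Q_n(m)=\max_{u\in T}\min_{v\in m}b(u,v)+\frac1{\sqrt n}\,\E\max_{v\in m}|\langle v,\xi\rangle|,
\qquad Q_n=\inf_mQ_n(m).
\]
\begin{Th}\label{poly}
In this setting, $(\E_\te\|\hat\te_m-\te\|^2)^{1/2}\le4Q_n(m)$ for all $\te\in\Theta$, and
\[
\frac1{10}\sup_{k\ge1}\om_k(n)\le R_n\le4Q_n\le144\sum_{j=0}^{\lceil\log_2d\rceil}\om_{2^j}(n).
\]
In particular $Q_n\le C\log(2d)\,R_n$. Thus, for every such $\Theta$, every $A$ and every seminorm, the infimum of the maximal risks of polyhedral estimators is at most $C\log(2d)R_n$.
\end{Th}
\noindent The bound on $Q_n$ is the counterpart of Theorem~2 of \cite{ALLR}: a small risk forces a small trade-off between bias and complexity. Here the conclusion holds whichever estimator achieves the small risk. If the terms $\om_{2^j}(n)$ decrease geometrically on both sides of their maximum, Theorem~\ref{poly} gives $R_n$ up to a constant. We make no claim about the cost of computing a good set $m$.

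\section{Illustrations and comparisons}\label{s:ill}

\subsection{A logarithmic factor is necessary}
\begin{Prop}\label{sharp}
For every $J\ge1$ and $d=2^{J+1}-2$, there is a norm on $\R^d$ such that, in model {\rm (G)} with $A$ the identity and $\Theta=[-1,1]^d$,
\[R_1\ge0.15\,J\qquad\text{and}\qquad\om(1)\le8.\]
\end{Prop}
\noindent By Theorem~\ref{poly}, the largest value of $R_n/\om(n)$ over symmetric Gaussian problems of rank at most $d$ is therefore exactly of order $\log(2d)$. For general convex sets, our results place it between the orders $\log(2d)$ and $\log^{3/2}(2d)$. We do not know the exact order in that case.

\subsection{The role of the assumptions}
Convexity cannot be dropped, even for a loss of rank one. Take
\[
\Theta=\Big\{(x,z):\ x\in[-1,1]^D,\ z=\frac1D\sum_{i}|x_i|\Big\},\qquad A(x,z)=x,\qquad\|(x,z)\|=|z|.
\]
Since $z$ is a $D^{-1/2}$-Lipschitz function of $x$, we have
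\[
\om_k(1)\le\frac{2\sqrt{k/D}}{2^k-1}\le\frac2{\sqrt D}.
\]
However, Cai and Low \cite{CL} proved that $R_1$ is of order $\log\log D/\log D$.

\noindent Some condition such as (\ref{env}) is needed for the lower bound in model (S). Let $\Theta$ be the set of all distributions on $2^k$ points, with the sup norm. The point masses show that $\om(t)=1$ as soon as $k\ge2t$, whereas the empirical frequencies give $R_n\le n^{-1/2}$ for all $k$.

\subsection{Density estimation and white noise}
These two experiments are asymptotically equivalent for densities which are bounded below and have smoothness larger than $1/2$ \cite{Nu}. The equivalence fails at smoothness $1/2$ \cite{BZ}. For convex models, the rates agree with no smoothness threshold.
\begin{Prop}\label{transfer}
Let $\Theta$ be a convex set of densities on $[0,1]^D$ with values in $[1/B,B]$. Let $\ell$ satisfy (\ref{conv}), with $\log N(\delta)=O(\delta^{-b})$ for some $b>0$. For every $\alpha>0$, property {\rm (i)} of Corollary~\ref{cor} holds for sampling from $\te$ if and only if it holds for the observation $Y=\te+n^{-1/2}\xi$ in $\mathbb{L}_2([0,1]^D)$.
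\end{Prop}
\noindent Indeed, the squared Hellinger distance lies between $|\te-\te'|^2/(4B)$ and $B|\te-\te'|^2/4$. Each packing modulus is thus bounded by the other one at a constant multiple of $t$, and Corollary~\ref{cor} applies with $S=B$.

\section{Proofs}\label{proofs}\label{s:proofs}
We write $H$ for Shannon entropy, $I$ for mutual information and $\|Z\|_{L^2}=(\E Z^2)^{1/2}$ for a real random variable $Z$. A \emph{description} is a random variable with finitely many values. Three standard facts will be used.
\begin{itemize}
\item[(a)] If $V$ is a description and $w\ge0$ satisfies $\sum_vw(v)\le1$, then $H(V)\le\E\log(1/w(V))$.
\item[(b)] Let $Z$ be a random vector and $\G$ a $\sigma$-field. If
\[\E\big[e^{\langle x,Z-\E[Z|\G]\rangle}\,\big|\,\G\big]\le e^{\tau|x|^2/2}\quad\text{for all }x,\]
then the variational formula for the Kullback--Leibler divergence gives
\[\E\big|\E[Z|V,\G]-\E[Z|\G]\big|^2\le2\tau\,I(V;Z|\G).\]
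\item[(c)] (Minimax theorem \cite{Fan}.) Let $K$ be a compact convex subset of a locally convex space and $K'$ a convex set. If $g:K\times K'\to\R$ is continuous and affine in its first variable and convex in its second, then $\inf_{K'}\max_Kg=\max_K\inf_{K'}g$.
\end{itemize}
By (\ref{conv}), $\ell$-balls are convex. All random points of $\Theta$ below lie in the convex hull of a finite set. On such a polytope, $\ell^2$ is Borel measurable and Jensen's inequality applies.

\subsection{Proof of Theorem \ref{main}}
Given a finitely supported prior $\pi$, draw $\te$ from $\pi$, then the data, and then $\te'$ from the posterior distribution, independently of $\te$ given the data. The pairs $(\te,\text{data})$ and $(\te',\text{data})$ have the same law.
\begin{Lemma}\label{bayes}
We have $R_n\le\sup_\pi\|\ell(\te,\te')\|_{L^2}$, the supremum being over finitely supported priors.
\end{Lemma}
\begin{proof}
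Call this supremum $s$, and let $\mathcal N$ be a finite $\eta$-net of $\Theta$. Both experiments are dominated by a $\sigma$-finite measure $\nu$. The randomized rules with values in $\mathcal N$ form a weak$^*$ compact convex subset of $L^\infty(\nu)^{\mathcal N}$, on which each risk is affine and continuous. For any $\pi$, the rule which returns the point of $\mathcal N$ nearest to $\te'$ has quadratic Bayes risk at most $(s+\eta)^2$. By (c), applied to minus the Bayes risk, a single rule has quadratic risk at most $(s+\eta)^2$ at every $\te$. By (\ref{conv}), replacing this rule with its barycenter does not increase the risk. Let $\eta\to0$.
\end{proof}

\noindent Fix $\pi$. We first write the data as a sequence $X_1,\dots,X_{nq}$. In model (S), set $q=1$. In model (G), project $Y$ on the span of $A(\operatorname{supp}\pi)$, which does not change the posterior. Let $D$ be the diameter of $A(\operatorname{supp}\pi)$, and let $q\ge D^2$ be a positive multiple of $J+1$. Consider independent observations
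\[X_i=A\te+\sqrt q\,\xi_i,\qquad1\le i\le nq,\]
where the $\xi_i$ are standard Gaussian vectors of this span. Their mean is sufficient and is distributed as the projection of $Y$. The law of $(\te,\te')$ is therefore unchanged.

\noindent Let $\F_i=\sigma(X_1,\dots,X_i)$ and
\[a_i=\E[\te|\F_i]=\E[\te'|\F_i].\]
Let $V$ be a description. It may depend on $\te$, on $\te'$ and on the whole sample. We set
\[
U_i=\E[\te|V,\F_i],\qquad U_i'=\E[\te'|V,\F_i],\qquad\Phi(i,V)=\|\ell(U_i,U_i')\|_{L^2}.
\]
The quantity $\Phi(i,V)$ measures how much of the distance between $\te$ and $\te'$ can be seen from $V$ and the first $i$ observations. By (\ref{conv}) and Jensen's inequality,
\begin{equation}\label{mono}
\Phi(i,V)\le\Phi(i',V)\qquad\text{for }i\le i'.
\end{equation}
The next lemma shows that, at most times, a short description hardly moves the posterior mean in the distance $h$.
\begin{Lemma}\label{loc}
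For every description $V$,
\[
\sum_{i=0}^{nq-1}\E\big[h^2(U_i,a_i)+h^2(U_i',a_i)\big]\le24\,q\,H(V).
\]
\end{Lemma}
\begin{proof}
We show that $\sum_i\E h^2(U_i,a_i)\le12qH(V)$. The argument uses only the joint law of $\te$ and the sample, so it applies to $\te'$ as well. Let
\[
I_i=I(V;X_{i+1}|\F_i),\qquad\tilde I_i=I(V;X_{i+1}|\te,\F_i).
\]
By the chain rule, $\sum_iI_i\le H(V)$ and $\sum_i\tilde I_i\le H(V)$.

\noindent In model (S), let $g_i$ be the density of $X_{i+1}$ given $(V,\F_i)$ and $\tilde g_i$ its density given $(V,\te,\F_i)$. Since $\te\mapsto p_\te$ is affine, its density given $\F_i$ is $p_{a_i}$. Thus
\[I_i=\E\,\KL(g_i,p_{a_i}),\qquad\tilde I_i=\E\,\KL(\tilde g_i,p_\te).\]
Averaging over $\te$ given $(V,\F_i)$ turns $(\tilde g_i,p_\te)$ into $(g_i,p_{U_i})$. By joint convexity, $\E\,\KL(g_i,p_{U_i})\le\tilde I_i$. The squared Hellinger distance is at most $\KL$, so the triangle inequality gives $\E h^2(U_i,a_i)\le2I_i+2\tilde I_i$. The sum is at most $4H(V)$.

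\noindent In model (G), let $z_i=\E[X_{i+1}|V,\F_i]$. By Hoeffding's lemma, (b) applies to $X_{i+1}$ given $\F_i$ with $\tau=q+D^2/4\le2q$. Hence $\E|z_i-Aa_i|^2\le4qI_i$. It also applies given $(\te,\F_i)$ with $\tau=q$. With Jensen's inequality, this gives
\[
\E|z_i-AU_i|^2\le\E\big|\E[X_{i+1}|V,\te,\F_i]-A\te\big|^2\le2q\tilde I_i.
\]
Therefore $\E h^2(U_i,a_i)\le8qI_i+4q\tilde I_i$, and we sum over $i$.
\end{proof}

\noindent Points close to a known center admit a short approximate description.
\begin{Lemma}\label{comp}
Let $t>0$, let $0\le i\le nq$ and let $V$ be a description. There is a description $V^+$ such that
\begin{align*}
\Phi(i,V)&\le\Phi(i,V^+)+4\om(t),\\
H(V^+)&\le(\log4)\Big(2+t\,\E\big[h^2(U_i,a_i)+h^2(U_i',a_i)\big]\Big).
\end{align*}
\end{Lemma}
\begin{proof}
Write $U_i=x_V$, where the finitely many points $x_v$ of the convex hull of $\operatorname{supp}\pi$ are $\F_i$-measurable. Let
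\[k_v=\max\big(1,\lceil t\,h^2(x_v,a_i)\rceil\big).\]
For each $k$, go through the indices $v$ with $k_v=k$ in a fixed order. Select $x_v$ if its $\ell$-distance to every point already selected for this $k$ exceeds $\om(t)$. The definition of $\om_k(t)$, with $\te_0=a_i$, shows that fewer than $2^k$ points are selected. Each $x_v$ is within distance $\om(t)$ of a point selected for $k_v$. Let $j_v$ be the rank of the first such point.

\noindent Set $Z=(k_V,j_V)$. This variable is $\sigma(V,\F_i)$-measurable. It has finitely many values, because $h$ is bounded on the convex hull of $\operatorname{supp}\pi$. Applying (a) with $w(k,j)=4^{-k}$ for $1\le j\le2^k$, we get
\[H(Z)\le(\log4)\,\E k_V\le(\log4)\big(1+t\,\E h^2(U_i,a_i)\big).\]
Construct $Z'$ from $U_i'$ in the same way, and let $V^+=(Z,Z')$. The entropy bound follows.

\noindent Since $\sigma(V^+,\F_i)\subset\sigma(V,\F_i)$, we have $\E[\te|V^+,\F_i]=\E[U_i|V^+,\F_i]$. Given $(V^+,\F_i)$, the point $U_i$ lies in a known $\ell$-ball of radius $\om(t)$. This ball is convex, so it contains the conditional mean. Hence
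\[\ell\big(U_i,\E[\te|V^+,\F_i]\big)\le2\om(t).\]
The same holds for $U_i'$ and $\te'$, and the triangle inequality concludes the proof.
\end{proof}

\noindent The recursion will end with the following bound.
\begin{Lemma}\label{seg}
For all $x,y\in\Theta$ and $t>0$, $\ell(x,y)\le\big(1+2\sqrt t\,h(x,y)\big)\om(t)$.
\end{Lemma}
\begin{proof}
Let $x_s=(1-s)x+sy$. In model (S), for $0<s<1$ and at points where $p_x+p_y>0$,
\[
\Big|\frac{\partial}{\partial s}\sqrt{p_{x_s}}\Big|=\frac{|p_y-p_x|}{2\sqrt{p_{x_s}}}\le|\sqrt{p_y}-\sqrt{p_x}|\Big(\frac1{2\sqrt s}+\frac1{2\sqrt{1-s}}\Big).
\]
Thus $h(x_s,x_{s'})\le|\gamma(s)-\gamma(s')|\,h(x,y)$ with $\gamma(s)=\sqrt s-\sqrt{1-s}$. In model (G) this holds with $\gamma(s)=s$. In both cases $\gamma$ is continuous and increasing, and $\gamma(1)-\gamma(0)\le2$. We can therefore cut the segment into $\max(1,\lceil2\sqrt t\,h(x,y)\rceil)$ pieces whose endpoints satisfy $h^2\le1/t$. The endpoints of each piece are at $\ell$-distance at most $\om_1(t)$.
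\end{proof}

\noindent We now carry out the halving recursion.
\begin{Lemma}\label{rec}
If $H(V_0)\le2^{J+1}$, then $\Phi(0,V_0)\le11J\om(t)$ with $t=n/(300J)$.
\end{Lemma}
\begin{proof}
In model (S) with $n\le J$, we have $h^2\le2\le1/t$. Then $\om(t)$ is the diameter of $\Theta$ and the claim is clear. In all other cases, the integer $r=\lfloor nq/(J+1)\rfloor$ satisfies $r\ge nq/(4J)$. Consider the consecutive blocks
\[B_j=\{jr,\dots,(j+1)r-1\},\qquad0\le j\le J.\]
Suppose that $V_j$ has been constructed, and let $U_i,U_i'$ be associated with it. By Lemma~\ref{loc}, there is a deterministic index $i_j\in B_j$ such that
\begin{equation}\label{good}
t\,\E\big[h^2(U_{i_j},a_{i_j})+h^2(U'_{i_j},a_{i_j})\big]\le\frac{24qt}{r}H(V_j)\le\frac{H(V_j)}3.
\end{equation}
If $j<J$, apply Lemma~\ref{comp} at time $i_j$ and set $V_{j+1}=V_j^+$. Using (\ref{mono}) and $i_j<i_{j+1}$, we obtain
\[
H(V_{j+1})\le3+\frac12H(V_j),\qquad\Phi(i_j,V_j)\le\Phi(i_{j+1},V_{j+1})+4\om(t).
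\]
It follows that $H(V_J)\le6+2^{-J}H(V_0)\le8$ and
\[\Phi(0,V_0)\le\Phi(i_0,V_0)\le\Phi(i_J,V_J)+4J\om(t).\]
Finally, apply Lemma~\ref{seg} to the pairs $(U_{i_J},a_{i_J})$ and $(U'_{i_J},a_{i_J})$. With (\ref{good}) for $j=J$, this gives
\[
\Phi(i_J,V_J)\le\big(2+2\sqrt{16/3}\,\big)\om(t)\le7\om(t).
\]
Since $4J+7\le11J$, the lemma is proved.
\end{proof}

\noindent To conclude, cover $\Theta$ by $N(\delta)$ balls of radius $\delta$. Let $V_0$ be the pair formed by the indices of the first ball containing $\te$ and of the first ball containing $\te'$. Then $H(V_0)\le2\log N(\delta)\le2^{J+1}$. By convexity of the balls, $\ell(\te,\E[\te|V_0])\le2\delta$, and likewise for $\te'$. Hence
\[\|\ell(\te,\te')\|_{L^2}\le4\delta+\Phi(0,V_0).\]
Theorem~\ref{main} follows from Lemmas~\ref{rec} and~\ref{bayes}.

\subsection{Proof of Theorem \ref{finite}}
Only the initial description changes.
\begin{Lemma}\label{init}
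Let $\Delta$ be a random vector with finitely many values, let $\|\cdot\|$ be a seminorm of rank $d$, and let $s^2=\E\|\Delta\|^2$. There is a function $V$ of $\Delta$ such that
\[H(V)\le5d\qquad\text{and}\qquad\big(\E\|\E[\Delta|V]\|^2\big)^{1/2}\ge s/2.\]
\end{Lemma}
\begin{proof}
We may assume that $s>0$. Let $\rho=\max(1,\lceil\|\Delta\|/s\rceil)$, so that $\E\rho\le2$. By the volume bound, the ball of radius $\rho s$ is covered by at most $(1+8\rho)^d$ balls of radius $s/4$. Let $V$ consist of $\rho$ and the index of the first of these balls which contains $\Delta$. Then $\|\Delta-\E[\Delta|V]\|\le s/2$, which gives the second claim. By (a) with $w=2^{-\rho}(1+8\rho)^{-d}$ and by concavity,
\[H(V)\le2\log2+d\log17\le5d.\qedhere\]
\end{proof}
\noindent Apply this lemma to $\Delta=\te-\te'$. Since $5d\le2^{J+1}$, Lemma~\ref{rec} gives
\[\|\ell(\te,\te')\|_{L^2}\le2\Phi(0,V)\le22J\om\big(n/(300J)\big).\]
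Lemma~\ref{bayes} yields the first assertion of the theorem. The others follow from (\ref{scale}) and Proposition~\ref{fano}.

\subsection{Proof of Theorem \ref{poly}}
The lower bound is part of Theorem~\ref{finite}. Write $\sigma=n^{-1/2}$.

\subsubsection{The risk of the polyhedral estimator}
Let $M=\max_{v\in m}|\langle v,\xi\rangle|$. The definition of $\hat\te_m$ gives $|\langle v,A(\hat\te_m-\te)\rangle|\le2\sigma M$ for all $v\in m$. Since $(\hat\te_m-\te)/2\in\Theta$, we have, for all $u\in T$ and $v\in m$,
\[\langle u,\hat\te_m-\te\rangle\le2b(u,v)+2\sigma M.\]
By the Gaussian Poincar\'e inequality,
\[\operatorname{Var}M\le\max_{v\in m}|v|^2\le\frac\pi2(\E M)^2,\]
so $\|M\|_{L^2}\le2\E M$. Minimizing over $v$ and maximizing over $u$ bounds the risk by $4Q_n(m)$.

\subsubsection{A dual bound for $Q_n$}
\begin{Lemma}\label{dual}
For every $\eta>0$, there is a random vector $\Delta$ with finitely many values in $\Theta$, defined jointly with $\xi$, such that
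\[A\Delta=\sigma\,\E[\xi|\Delta]\qquad\text{and}\qquad Q_n\le2\,\E\|\Delta\|+\eta.\]
\end{Lemma}
\begin{proof}
By compactness, there is a finite symmetric set $T_0\subset T$ such that each $u\in T$ admits $u'\in T_0$ with $\max_{\te\in\Theta}\langle u-u',\te\rangle\le\eta$. For a family $\mathbf v=(v_u)_{u\in T_0}$, let
\[F(\mathbf v)=\E\max_{u\in T_0}\{b(u,v_u)+\sigma\langle v_u,\xi\rangle\}.\]
The function $F$ is convex. As $\Theta$ and the law of $\xi$ are symmetric, it is invariant under $(v_u)\mapsto(-v_{-u})$. Its infimum may thus be taken over families with $v_{-u}=-v_u$. For such a family,
\[F(\mathbf v)=\E\max_{u\in T_0}\{b(u,v_u)+\sigma|\langle v_u,\xi\rangle|\}.\]
Since $b\ge0$, the set $m=\{v_u:u\in T_0\}$ satisfies $Q_n(m)\le2F(\mathbf v)+\eta$. Hence $\inf F\ge0$ and $Q_n\le2\inf F+\eta$.

\noindent Now $F(\mathbf v)$ is the maximum of $\E[b(\hat u,v_{\hat u})+\sigma\langle v_{\hat u},\xi\rangle]$ over all randomized rules which choose $\hat u\in T_0$ from $\xi$. These rules form a weak$^*$ compact convex set. By (c), one of them satisfies
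\[
\inf F=\sum_{u}\P(\hat u=u)\inf_v\{b(u,v)+\langle v,z_u\rangle\},\qquad z_u=\sigma\E[\xi|\hat u=u],
\]
where the sum is over the values of positive probability. By (c) again,
\[
\inf_v\{b(u,v)+\langle v,z_u\rangle\}=\max\{\langle u,\te\rangle:\ \te\in\Theta,\ A\te=z_u\},
\]
with the value $-\infty$ if this set is empty. Since $\inf F\ge0$, none of these sets is empty. Choose a maximizer $\te_u$ in each, and let $\Delta=\te_{\hat u}$. Then $A\Delta=\sigma\E[\xi|\hat u]$, and conditioning on $\Delta$ gives the first claim. Finally, $\inf F=\E\langle\hat u,\Delta\rangle\le\E\|\Delta\|$.
\end{proof}

\subsubsection{The recursion}
Let $\Delta$ be given by Lemma~\ref{dual}, let $s^2=\E\|\Delta\|^2$ and let $L=\lceil\log_2d\rceil$. We construct functions $V_L,V_{L-1},\dots,V_0$ of $\Delta$ such that $H(V_j)\le5\cdot2^j$. We write
\[\Delta_j=\E[\Delta|V_j]\in\Theta,\qquad s_j^2=\E\|\Delta_j\|^2.\]
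Lemma~\ref{init} provides $V_L$, with $s_L\ge s/2$.

\noindent Suppose that $V_j$ is given, and put $k=2^j$. Since $A\Delta_j=\sigma\E[\xi|V_j]$, (b) gives $\E|A\Delta_j|^2\le10k/n$. Hence
\[\rho=\max\big(1,\big\lceil|A\Delta_j|\sqrt{n/k}\,\big\rceil\big)\qquad\text{satisfies}\qquad\|\rho\|_{L^2}\le1+\sqrt{10}<4.2.\]
The point $\Delta_j$ belongs to
\[K_\rho=\{\te\in\Theta:\ |A\te|\le\rho\sqrt{k/n}\},\]
and $K_\rho/\rho\subset K_1$. By the definition of $\om_k(n)$ with $\te_0=0$, a subset of $K_\rho$ whose mutual distances exceed $\rho\,\om_k(n)$ has fewer than $2^k$ points. So $K_\rho$ is covered by fewer than $2^k$ balls of radius $\rho\,\om_k(n)$.

\noindent If $j\ge1$, let $V_{j-1}$ consist of $\rho$ and the index of the first of these balls which contains $\Delta_j$. By (a) with $w=2^{-\rho-k}$, and since $k\ge2$,
\[H(V_{j-1})\le(k+4.2)\log2\le5k/2.\]
Moreover $\Delta_{j-1}=\E[\Delta_j|V_{j-1}]$ lies in the same ball as $\Delta_j$. Therefore
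\[s_j\le s_{j-1}+9\,\om_{2^j}(n).\]
If $j=0$, both $0$ and $\Delta_0/\rho$ lie in $K_1$. Then $\|\Delta_0\|\le\rho\,\om_1(n)$, so $s_0\le9\om_1(n)$. Summing these bounds, we get
\[
Q_n\le2s+\eta\le4s_L+\eta\le36\sum_{j=0}^L\om_{2^j}(n)+\eta.
\]
Letting $\eta\to0$ proves Theorem~\ref{poly}.

\subsection{Proof of Proposition \ref{fano}}\label{s:fano}
Let $\te_0,\dots,\te_{2^k}$ be as in the definition of $\om_k(t)$, with separation $\varepsilon>0$. Let $I$ be the mutual information between the data and an index chosen uniformly in $\{1,\dots,2^k\}$. By Fano's inequality, a test which finds the index with probability at least $0.9$ forces
\[I\ge0.9\,k\log2-0.33>k/4.\]
So, if $I\le k/4$, every estimator has error at least $\varepsilon/2$ with probability at least $0.1$ at one of the $\te_i$. This gives $R_n\ge\varepsilon/7$.

\noindent In model (G) with $t=2n$, we have $I\le nk/(2t)=k/4$.

\noindent In model (S), take $t=100n\lambda$ with $\lambda=\log(enS)\ge1$, and let
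\[g=(1-1/t)\,p_{\te_0}+f/(St).\]
Then $p_{\te_i}\le St\,g$. By convexity, the squared Hellinger distance between $p_{\te_i}$ and $g$ is at most $(k+2)/t\le3k/t$. We use the inequality
\[\KL(p,g)\le\big(2+\log\|p/g\|_\infty\big)\int(\sqrt p-\sqrt g)^2d\mu\]
of \cite[Lemma 5]{BM}. Since $2+\log(St)=1+\lambda+\log(100\lambda)\le7\lambda$, we obtain
\[I\le n\max_i\KL(p_{\te_i},g)\le21\,n\lambda k/t\le k/4.\]

\subsection{Proof of Proposition \ref{sharp}}
Split $x\in\R^d$ into blocks $x^{(j)}\in\R^{2^j}$, $1\le j\le J$, and set
\[\|x\|=\sum_{j=1}^J2^{-j}\|x^{(j)}\|_{\ell_1}.\]
Under the uniform prior on $\{-1,1\}^d$, any estimator gets the sign of a given coordinate wrong with probability at least $\P(\mathcal N(0,1)>1)>0.15$. Hence $R_1\ge0.15J$.

\noindent Now take $2^k$ points of the cube within Euclidean distance $\sqrt k$ of a common center. Let $j_0\ge-1$ be the integer such that $2^{j_0+1}\le k<2^{j_0+2}$. For each coordinate of each block $j\le j_0$, divide $[-1,1]$ into $2^{j_0-j}$ equal intervals. This divides the cube into fewer than $2^k$ cells, because
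\[\sum_{1\le j\le j_0}2^j(j_0-j)<2^{j_0+1}\le k.\]
Two of the points, say $x$ and $y$, thus share a cell. Using the size of the intervals for $j\le j_0$ and the Cauchy--Schwarz inequality for $j>j_0$, we find
\[
\|x-y\|\le\sum_{j\le j_0}2^{1+j-j_0}+|x-y|\Big(\sum_{j>j_0}2^{-j}\Big)^{1/2}\le4+2\sqrt{k\,2^{-j_0}}\le8.
\]
So $\om_k(1)\le8$ for every $k$.

\begin{thebibliography}{99}
\bibitem{AMS} S. Artstein, V. Milman and S. Szarek. Duality of metric entropy. \emph{Ann. of Math.} 159, 2004.
\bibitem{AAV} A. Asadi, E. Abbe and S. Verd\'u. Chaining mutual information and tightening generalization bounds. \emph{NeurIPS}, 2018.
\bibitem{ALLR} F. Autin, E. Le Pennec, J.-M. Loubes and V. Rivoirard. Maxisets for model selection. arXiv:0802.4192, 2008.
\bibitem{Bi} L. Birg\'e. Approximation dans les espaces m\'etriques et th\'eorie de l'estimation. \emph{Z. Wahrsch. Verw. Gebiete} 65, 1983.
\bibitem{BM} L. Birg\'e and P. Massart. Minimum contrast estimators on sieves: exponential bounds and rates of convergence. \emph{Bernoulli} 4, 1998.
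\bibitem{BZ} L. Brown and C.-H. Zhang. Asymptotic nonequivalence of nonparametric experiments when the smoothness index is $1/2$. \emph{Ann. Statist.} 26, 1998.
\bibitem{CL} T. Cai and M. Low. Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. \emph{Ann. Statist.} 39, 2011.
\bibitem{CF} F. Chen, D. Foster, Y. Han, J. Qian, A. Rakhlin and Y. Xu. Assouad, Fano, and Le Cam with interaction: a unifying lower bound framework and characterization for bandit learnability. \emph{NeurIPS}, 2024.
\bibitem{Do} D. Donoho. Statistical estimation and optimal recovery. \emph{Ann. Statist.} 22, 1994.
\bibitem{DL} D. Donoho and R. Liu. Geometrizing rates of convergence, II and III. \emph{Ann. Statist.} 19, 1991.
\bibitem{El} R. Eldan. Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. \emph{Probab. Theory Related Fields} 176, 2020.
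\bibitem{Fan} K. Fan. Minimax theorems. \emph{Proc. Nat. Acad. Sci. USA} 39, 1953.
\bibitem{FKQR} D. Foster, S. Kakade, J. Qian and A. Rakhlin. The statistical complexity of interactive decision making. arXiv:2112.13487, 2021.
\bibitem{IK} I. Ibragimov and R. Has'minskii. \emph{Statistical Estimation: Asymptotic Theory}. Springer, 1981.
\bibitem{JN09} A. Juditsky and A. Nemirovski. Nonparametric estimation by convex programming. \emph{Ann. Statist.} 37, 2009.
\bibitem{JN18} A. Juditsky and A. Nemirovski. Near-optimality of linear recovery from indirect observations. \emph{Math. Stat. Learn.} 1, 2018.
\bibitem{JN20} A. Juditsky and A. Nemirovski. On polyhedral estimation of signals via indirect observations. \emph{Electron. J. Stat.} 14, 2020.
\bibitem{LC} L. Le Cam. Convergence of estimates under dimensionality restrictions. \emph{Ann. Statist.} 1, 1973.
\bibitem{Ne} M. Neykov. On the minimax rate of the Gaussian sequence model under bounded convex constraints. \emph{IEEE Trans. Inform. Theory} 69, 2023.
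\bibitem{Ne2} M. Neykov. Fast near-optimal estimation over symmetric norm balls. arXiv:2606.01554, 2026.
\bibitem{Nu} M. Nussbaum. Asymptotic equivalence of density estimation and Gaussian white noise. \emph{Ann. Statist.} 24, 1996.
\bibitem{PW} Y. Polyanskiy and Y. Wu. Dualizing Le Cam's method for functional estimation. arXiv:1902.05616.
\bibitem{RV} D. Russo and B. Van Roy. An information-theoretic analysis of Thompson sampling. \emph{J. Mach. Learn. Res.} 17, 2016.
\bibitem{RZ} D. Russo and J. Zou. Controlling bias in adaptive data analysis using information theory. \emph{AISTATS}, 2016.
\bibitem{SN} S. Shrotriya and M. Neykov. Revisiting Le Cam's equation: exact minimax rates over convex density classes. arXiv:2210.11436, 2022.
\bibitem{TJ} N. Tomczak-Jaegermann. Dualit\'e des nombres d'entropie pour des op\'erateurs \`a valeurs dans un espace de Hilbert. \emph{C. R. Acad. Sci. Paris} 305, 1987.
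\bibitem{YB} Y. Yang and A. Barron. Information-theoretic determination of minimax rates of convergence. \emph{Ann. Statist.} 27, 1999.
\end{thebibliography}
\end{document}
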